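# Petrie-type rigidity for actions of a five-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jang proved that an almost complex $2n$-manifold with an effective $T^n$-action and Euler number $n+1$ has the weights of a linear action on $\mathbb{CP}^n$. We classify the weights of $T^5$-actions with $n+1$ fixed points, for every $n$, provided that some equivariant class of degree two has nonzero top intersection number. Exactly five families occur. Without this proviso we obtain Jang's conclusion in rank greater than $(3n+1)/4$, and in the sharp range of rank greater than $(n+1)/2$ if the Todd genus is nonzero. We also prove Petrie's conjecture for smooth $T^5$-actions in every dimension.

## 1. Introduction

Manifolds are smooth, closed and connected, and $n\ge1$. Actions on almost complex manifolds preserve the almost complex structure. Throughout, $T$ is a torus of rank $r$ and $V=\mathrm{Hom}(T,S^1)\otimes\mathbb Q=H^2(BT;\mathbb Q)$. A finite fixed point set has $\chi(M)$ elements.

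### Previous results

Let $T$ act effectively on an almost complex manifold $M^{2n}$ with $n+1$ fixed points. Jang [J1] proved that if $r=n$, then the weights are those of a linear action on $\mathbb{CP}^n$. As he notes, this also follows from Masuda's theory of multi-fans. For smaller tori, the classifications I know of restrict the dimension or the first Chern class:

- The cases $n\le3$ are treated in [J2, J3, JKMS, To].
- Hamiltonian actions with $n=4$ are treated in [GS, JT].
- Hattori [Ha] treats $c_1=(n+1)x$ and $c_1=nx$ for a suitable integral class $x$.
- Hamiltonian GKM spaces of large pseudoindex are treated in [HG].

Jang's theorem is modelled on Petrie's conjecture [P1]: a homotopy $\mathbb{CP}^n$ with a nontrivial smooth circle action has the standard Pontryagin class. The conjecture is known for $n\le4$ (see [J1] for references), and Petrie proved it for $T^n$-actions [P2]. The best rank bound I know of is due to Dessai and Wilking [DW], who require $r>(n+1)/4$.

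### New results

**Theorem A.** *Let $T$ act effectively on an almost complex manifold $M^{2n}$ with exactly $n+1$ fixed points. Suppose that $r\ge5$ and that*
$$\textstyle\int_M x^n\ne0\quad\text{for some }x\in H^2_T(M;\mathbb Q).\tag{$\dagger$}$$
*Then the fixed points can be labelled by a set $A\subset V$ so that the weights are given by one row of the following table, in which $b$ runs over $A$. All five rows occur.*

| Model | Condition on $A$ | Weights at $a\in A$ |
|---|---|---|
| $\mathbb{CP}^n$ | none | $b-a\ (b\ne a)$ |
| quadric $Q_n$, $n$ odd | $A=-A$, $0\notin A$ | $b-a\ (b\ne\pm a)$ and $-a$ |
| twisted $Q_n$, $n$ odd | $A=-A$, $0\notin A$ | $b-a\ (b\ne\pm a)$ and $a$ |
| twisted $\mathbb{CP}^n$, $n$ odd | $A=-A$, $0\notin A$ | $b-a\ (b\ne\pm a)$ and $2a$ |
| twisted $\mathbb{CP}^n$, $n$ even | $A=-A$, $0\in A$ | for $a\ne0$: $b-a\ (b\ne0,\pm a)$, $a$ and $2a$; for $a=0$: all $b\ne0$ |

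By localization, $M$ then has the Chern numbers and the $\chi_y$-genus of its model. Condition $(\dagger)$ holds if $c_1^n[M]\ne0$, or if $M$ has the rational cohomology ring of $\mathbb{CP}^n$. It also holds for Hamiltonian actions: approximate the equivariant symplectic class by a rational class.

In the twisted rows no fixed point has its weights in an open half-space, so the Todd genus is zero. These rows therefore do not occur for Hamiltonian actions. For a Hamiltonian action with $n+1$ fixed points, the weights determine the integral cohomology ring and the Chern classes [To]. This gives the following.

**Corollary.** *A symplectic $2n$-manifold with an effective Hamiltonian $T^5$-action with $n+1$ fixed points has the weights, integral cohomology ring and Chern classes of $\mathbb{CP}^n$, or of $Q_n$ with $n$ odd.*

In higher rank, $(\dagger)$ is unnecessary.

**Theorem B.** *Let $T$ act effectively on an almost complex manifold $M^{2n}$ with at least one and at most $n+1$ fixed points. Suppose that either*

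1. *$r>(3n+1)/4$, or*
2. *$r>(n+1)/2$ and the Todd genus of $M$ is nonzero.*

*Then there are exactly $n+1$ fixed points, and the weights are those of a linear action on $\mathbb{CP}^n$.*

The case $r=n\ge2$ of (1) recovers Jang's theorem. The last result needs neither an almost complex structure nor isolated fixed points.

**Theorem C (Petrie's conjecture for $T^5$).** *Suppose that $H^*(M;\mathbb Z)=\mathbb Z[x]/(x^{n+1})$ with $\deg x=2$, and that $T^5$ acts smoothly and effectively on $M$. Then $p(M)=(1+x^2)^{n+1}$.*

**Sharpness.** Let $T^2\subset G_2$ act on the almost complex sphere $S^6$.

- Condition $(\dagger)$ cannot be dropped from Theorem A. The manifold $S^6\times S^6\times\mathbb{CP}^1$ has $n=7$, $r=5$, eight fixed points and Todd genus zero, whereas the twisted rows force $r\le(n+1)/2$.
- Theorem A fails for $r=2$, by a ten-dimensional coadjoint orbit of $G_2$ [Li]. I do not know whether it holds for $r=3$ or $r=4$.
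- Theorem B(2) fails at $r=(n+1)/2$ for every odd $n\ge3$, by the quadric.
- Theorem B(1) fails at $r=(3n+1)/4$ for $S^6\times\mathbb{CP}^2$. I do not claim that this bound is optimal for large $n$.

**Method.** The Sylvester–Gallai theorem places any three fixed components inside an invariant submanifold whose weights split into two parts. There the weights can be computed exactly. The use of Sylvester–Gallai for torus weights goes back to Skjelbred (see [Ni]) and is closely related to the splitting theorem of Kennard, Wiemeler and Wilking [KWW].

## 2. Systems of weights

Let $\widehat V$ be a rational vector space of dimension $r+1$ with a linear form $h$ whose kernel is $V$. Let $X\subset h^{-1}(1)$ be a finite set spanning $\widehat V$.

A *flat* is a subspace spanned by a nonempty subset of $X$. Flats of dimension 2 and 3 are called *lines* and *planes*. Put $X_G=X\cap G$. For $p\in X$ define
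$$\pi_p:\widehat V\to V,\qquad \pi_p(b)=b-h(b)p .$$
Then $\ker\pi_p=\mathbb Qp$. For $q\in X$ we have $\pi_p(q)=q-p$, and the maps $\pi_p,\pi_q$ agree modulo $\mathbb Q(q-p)$.

A *measure* is a finitely supported $\mathbb Q$-valued function, and $[v]$ is the unit mass at $v$. For measures on $V$, write $D\equiv D'\pmod w$ if their push-forwards to $V/\mathbb Qw$ agree. Write $D|_G$ for the restriction of $D$ to $G\cap V$.

A *system* on a flat $G$ is a family $(E_p)_{p\in X_G}$ of measures on $V$ such that:

- **(S1)** $E_p$ is supported on $\bigcup_{q\in X_G}\mathbb Q(q-p)$;
- **(S2)** $E_p\equiv E_q\pmod{q-p}$ for $p\ne q$.

The restriction of a system to a smaller flat is again a system.

A flat $F$ *splits over* a flat $B$ if
$$F=P_1+P_2\quad\text{and}\quad X_F\subset P_1\cup P_2,$$
where $P_1\ne P_2$ are flats of dimension $\dim B+1$ containing $B$. We then put $Z_i=X_{P_i}\setminus B$. These sets are nonempty. For $p\in Z_1$ and $q\in Z_2$, the line $\langle p,q\rangle$ meets $B$ only in $0$ and contains no third point of $X$.

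**Lemma 2.1.** *If $r\ge5$, then for every plane $B$ some flat splits over $B$.*

*Proof.* We have $\dim\widehat V/B\ge3$, so the image of $X\setminus B$ in $\mathbb P(\widehat V/B)$ is not collinear. By the Sylvester–Gallai theorem, some projective line contains exactly two of its points. Take these to be $P_1/B$ and $P_2/B$. ∎

**Lemma 2.2.** *Let $F$ split over $B$.*

(a) *Let $b\in X_B$, $p\in Z_1$ and $q\in Z_2$. If a measure $D$ on $V$ is supported in $P_1\cup P_2$, and $D\equiv0$ both modulo $p-b$ and modulo $q-b$, then $D=0$.*

(b) *Let $(E_p)$ be a system on $F$ such that $E_p$ is supported in $P_i$ whenever $p\in Z_i$. Then there is a measure $\varepsilon$ on $B$ with $E_p=\pi_{p*}\varepsilon$ for all $p\in X_F$.*

*Proof.* (a) For $v\in P_2\setminus B$, the set $v+\mathbb Q(p-b)$ meets $P_1\cup P_2$ only in $v$. Hence $D(v)=0$. By symmetry, $D$ is supported in $B$. For $v\in B$, the set $v+\mathbb Q(p-b)$ meets $B$ only in $v$, so $D=0$.

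(b) For $p\in Z_i$, the map $\pi_p:B\to P_i\cap V$ is an isomorphism. Thus $E_p=\pi_{p*}\varepsilon_p$ for a unique measure $\varepsilon_p$ on $B$.

For $p\in Z_1$ and $q\in Z_2$, the maps $\pi_p,\pi_q$ induce the same map $B\to V/\mathbb Q(q-p)$. It is injective because $B\cap\langle p,q\rangle=0$. So (S2) gives $\varepsilon_p=\varepsilon_q$, and all these measures equal a single measure $\varepsilon$. For $b\in X_B$, apply (a) to $E_b-\pi_{b*}\varepsilon$. ∎

## 3. Localization

Let $N$ be an almost complex $T$-manifold with finite nonempty fixed set. The action need not be effective. Let $W_p$ be the multiset of weights at $p$, viewed as a measure, and let $e_p\in\mathrm{Sym}\,V$ be their product. Write $\alpha_p$ for the restriction of an equivariant class $\alpha$ to $p$.

For a subspace $U\subset V$, let $T_U$ be the subtorus whose Lie algebra is the annihilator of $U$. The *face* $N(p,U)$ is the component of $N^{T_U}$ through $p$. It is an almost complex $T$-manifold, and its weights are the weights of $N$ that lie in $U$. As $q$ runs over its fixed points, $W_q$ is constant modulo $U$. So is $x_q$, for any $x\in H^2_T(N;\mathbb Q)$.

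Similarly, for a character $w$:
$$\text{if }p,q\text{ lie in one component of }N^{\ker w},\text{ then }W_p\text{ and }W_q\text{ agree modulo }\mathbb Zw.\tag{1}$$

The next lemma is a standard application of the formula $\int_N\alpha=\sum_p\alpha_p/e_p$; compare [Ha].

**Lemma 3.1.** *Let $\dim N=2d$, and suppose that $x\in H^2_T(N;\mathbb Q)$ has pairwise distinct values $x_p$. Then $N$ has at least $d+1$ fixed points. If it has exactly $d+1$, the following hold.*

(a) *$e_p=\lambda\prod_{q\ne p}(x_q-x_p)$, with $\lambda\in\mathbb Q^*$ independent of $p$.*

(b) *For each $\alpha\in H_T^{2j}(N;\mathbb Q)$ there is a homogeneous $f\in(\mathrm{Sym}\,V)[z]$ of degree $j$ with $\alpha_p=f(x_p)$ for all $p$.*

(c) *The fixed points of $N(p,U)$ are the $q$ with $x_q-x_p\in U$. Their number is $\dim_{\mathbb C}N(p,U)+1$.*

*Proof.* Localization gives
$$\int_N\prod_{q\ne p}(x_q-x)=\frac{\prod_{q\ne p}(x_q-x_p)}{e_p}\ne0 .$$
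So the product has at least $d$ factors. If it has exactly $d$, the left side equals $(-1)^d\int_Nx^d$. This proves (a).

For (b), put $\Phi(z)=\prod_q(z-x_q)$. By localization, the polynomial $\int_N\alpha\,\frac{\Phi(z)-\Phi(x)}{z-x}$ takes the value $\alpha_p\int_Nx^d$ at $z=x_p$.

For (c), part (a) and unique factorization show that $\dim_{\mathbb C}N(p,U)+1$ is the number of $q$ with $x_q-x_p\in U$. Every fixed point of the face is such a $q$. By the first assertion, applied to the face, all such $q$ occur. ∎

In particular, if $N$ has only one fixed point, then $N$ is a point.

## 4. Proof of Theorem A

The values $x_p$ are distinct. Otherwise some monic polynomial of degree $n$ in $x$ would vanish at all fixed points, and localization would give $\int_Mx^n=0$.

Put $\widehat V=V\oplus\mathbb Qz$ with $h(z)=-1$, and identify each fixed point $p$ with $x_p-z$. This defines $X$. The map $\pi_p$ extends to the substitution $z\mapsto x_p$ on $\mathrm{Sym}\,\widehat V$, whose kernel is the ideal $(p)$.

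The action is effective, so the weights at $p$ span $V$. By Lemma 3.1, $X$ spans $\widehat V$ and $(W_p)$ is a system. Moreover, each flat $G$ has a face $M_G$ with fixed set $X_G$, to which all parts of Lemma 3.1 apply.

For $c\in\mathbb Q^*$, the measures
$$L_p^{G,c}=\sum_{q\in X_G\setminus\{p\}}[c(q-p)]$$
form a system on $G$. Call $G$ *$c$-linear* if $W_p|_G=L_p^{G,c}$ for all $p\in X_G$.

Call $G$ *$c$-twisted with centre $o$* if $X_G$ is invariant under $p\mapsto2o-p$ and $W_p|_G=L_p^{G,c}+\pi_{p*}\varepsilon$ for all $p\in X_G$, where either

- $o\notin X$ and $\varepsilon=[kco]-[2co]$ with $k\in\{1,-1,-2\}$, or
- $o\in X$ and $\varepsilon=[-co]+[-2co]-[co]-[2co]$.

With the labels $a=c(p-o)$, these are the last four rows of the table. We must therefore show that $\widehat V$ is $c$-linear or $c$-twisted for some $c$.

### 4.1. Planes

**Proposition 4.1.** *Every plane $B$ is $c$-linear or $c$-twisted for some $c$.*

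*Proof.* Choose $F$ splitting over $B$, with $|Z_2|\le|Z_1|$. For $p\in Z_1$ and $q\in Z_2$, the face $M_{\langle p,q\rangle}$ is a surface. Its weights are $c_{pq}(q-p)$ at $p$ and $c_{pq}(p-q)$ at $q$, for some $c_{pq}\in\mathbb Q^*$.

**Step 1: all $c_{pq}$ are equal.** The torus $T_{P_1\cap V}$ fixes $M_{P_1}$. It splits the normal bundle of $M_{P_1}$ in $M_F$ into isotypic summands $\nu_\gamma$, where $\gamma\in V/(P_1\cap V)=\widehat V/P_1$. Let $f_\gamma\in\mathrm{Sym}\,\widehat V$ represent the equivariant Euler class of $\nu_\gamma$, as in Lemma 3.1(b).

Apply Lemma 3.1(a) to $M_F$ and to $M_{P_1}$. It gives $\lambda'\in\mathbb Q^*$ such that
$$\prod_\gamma f_\gamma-\lambda'\prod_{q\in Z_2}q$$
is divisible by every $p\in X_{P_1}$. This polynomial is homogeneous of degree $|Z_2|<|X_{P_1}|$, so it is zero. Hence each $q\in Z_2$ divides some $f_{\gamma(q)}$.

At every $p\in Z_1$, the bundle $\nu_{\gamma(q)}$ therefore has a weight proportional to $q-p$. This weight must be $c_{pq}(q-p)$. So $c_{pq}q\equiv\gamma(q)$ modulo $P_1$, and $c_{pq}=c_q$ does not depend on $p$.

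Now let $y\in\widehat V$ represent the equivariant first Chern class of the normal bundle of $M_{P_2}$ in $M_F$. At a point $b\in X_B$ the weights of this bundle lie in $P_1$, so $y=\pi_b(y)+h(y)b\in P_1$. At $q\in Z_2$ we have
$$\pi_q(y)=\pi_q\Big(c_q\sum_{p\in Z_1}p\Big).$$
Since $\pi_q$ is injective on $P_1$, it follows that $c_q=h(y)/|Z_1|$ for every $q$.

For the rest of this proof, rescale $x$ so that the common value is $1$, and write $L_p=L_p^{F,1}$. Lemma 2.2(b) now applies to the system $W_p|_F-L_p$. It gives an integer-valued measure $\varepsilon$ on $B$ with
$$W_p|_F=L_p+\pi_{p*}\varepsilon\qquad(p\in X_F).\tag{2}$$

**Step 2: the shape of $\varepsilon$.** For $p\in Z_1$, the map $\pi_p$ is injective on $B$. Hence $\varepsilon(0)=0$, and by Lemma 3.1(a), $\varepsilon$ has total mass zero on every one-dimensional subspace $I\subset B$. Thus
$$\rho_I=\prod_{v\in I\setminus0}v^{\varepsilon(v)}$$
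is a nonzero rational number.

By (2), the constant $\lambda$ of $M_F$, computed at $p\in Z_1$, is $\prod_I\rho_I$. Computed at $b\in X_B$, it is $\prod_{I\ne\mathbb Qb}\rho_I$. Therefore
$$\rho_{\mathbb Qb}=1\qquad(b\in X_B).\tag{3}$$

Suppose that $\varepsilon(v)<0$. Since $W_p\ge0$, equation (2) shows that $\varepsilon(v)=-1$ and that
$$p+\pi_p(v)=v+(1-h(v))p\in X\quad\text{for every }p\in Z_1 .$$
If $h(v)=1$, this says that $v\in X_B$.

Otherwise the map $p\mapsto v+(1-h(v))p$ permutes the finite set $Z_1$. Reducing modulo $B$ gives $1-h(v)=\pm1$. Averaging over $Z_1$ gives $v=h(v)o$, where $o$ is the centroid of $Z_1$. As $v\ne0$, we get $v=2o$.

So $\varepsilon$ can be negative only at points of $X_B$ and at $2o$. By (3), a subspace $\mathbb Qb$ with $b\in X_B$ cannot contain exactly one negative point, since its single positive point would have to coincide with it. Hence either $\varepsilon=0$, in which case we are done, or one of the following holds:

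(i) $o\notin X$ and $\varepsilon=[k_1o]-[2o]$, with $k_1\ne0,2$;

(ii) $o\in X$ and $\varepsilon=[k_1o]+[k_2o]-[o]-[2o]$, with $k_1k_2=2$ and $k_i\ne1,2$.

In both cases, (2) and $W_p\ge0$ give $2o-p\in X_F$ for all $p\in X_F$.

**Step 3: the values $k_i$.** Take $p\in Z_1$ and $q\in Z_2$, and apply (1) with $w=q-p$. The measures $L_p$ and $L_q$ agree modulo $\mathbb Zw$. So do the vectors $j(o-p)$ and $j(o-q)$ for $j\in\mathbb Z$. Hence each $k_i(o-p)$ is congruent modulo $\mathbb Zw$ to some $k_{i'}(o-q)$.

The vectors $o-p$ and $o-q$ are independent, and their difference is $w$. Thus $k_i\in\mathbb Z$. In case (ii) this gives $\{k_1,k_2\}=\{-1,-2\}$.

In case (i), suppose that $|k_1|\ge3$. Choose $p\in Z_1$ farthest from $o$ in some Euclidean norm. Put $p'=2o-p$ and $w=k_1(o-p)$. The component of $M^{\ker w}$ through $p$ has positive dimension and lies in $M_{\langle p,p'\rangle}$.

The fixed points of that face lie in $Z_1$, and its weights at a fixed point $s$ have the form $s'-s$ or $k_1(o-s)$. By the choice of $p$, the only integer multiples of $w$ among these weights are $w$ at $p$ and $-w$ at $p'$. So the component contains $p'$.

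Take $q\in Z_2$. By (1), $q-p+jw$ is a weight at $p'$ for some $j\in\mathbb Z$. It lies in $F\setminus P_1$, so it equals $q'-p'$ for some $q'\in Z_2$. Then
$$(2+jk_1)(o-p)=q'-q\in P_2 .$$
This forces $2+jk_1=0$, a contradiction. Hence $k_1\in\{1,-1,-2\}$.

Restricting (2) to $B$ proves the proposition. ∎

### 4.2. From planes to the whole manifold

Choose a linear function on $\widehat V$ that is injective on $X$, and let $p$ be the lowest point of $X$. List the lines through $p$ as $\Lambda_1,\dots,\Lambda_m$, so that their highest points $b_1,\dots,b_m\in X$ are in increasing order.

Say that $\Lambda_i$ has *colour $c$* if $W_p|_{\Lambda_i}=L_p^{\Lambda_i,c}$. A line has at most one colour, because the vectors $q-p$ on it have nonzero sum.

Let $\Pi$ be a plane through $p$, and let $c$ be its constant from Proposition 4.1. We consider only lines through $p$.

- If $\Pi$ is $c$-linear, all its lines have colour $c$.
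- If $\Pi$ is $c$-twisted, its highest point is $b=2o-p$. Its last line therefore passes through $o$ and does not have colour $c$. All its other lines have colour $c$. The reflection $q\mapsto p+b-q$ permutes the points of $X_\Pi$ off the last line. In particular, there are at least two other lines.

It follows that every $\Lambda_i$ with $i<m$ has a colour. Let $c$ be the colour of $\Lambda_1$.

**Claim.** *The lines $\Lambda_1,\dots,\Lambda_{m-1}$ all have colour $c$.*

Suppose not, and let $j<m$ be least such that $\Lambda_j$ has a colour $c'\ne c$. The plane $\Lambda_j+\Lambda_{j+1}$ has constant $c'$. If $\Lambda_{j+1}$ had colour $c$, it would be the last line of this plane. The plane would then contain a line $\Lambda_i$ of colour $c'$ with $i<j$, which is impossible. So neither $\Lambda_j$ nor $\Lambda_{j+1}$ has colour $c$.

Let $i<j$ and $k\in\{j,j+1\}$. The plane $\Lambda_i+\Lambda_k$ has constant $c$, so it is twisted with last line $\Lambda_k$. Its other lines have colour $c$ and index less than $k$, hence less than $j$. Thus $q\mapsto p+b_k-q$ permutes the nonempty set $\bigcup_{i<j}X_{\Lambda_i}\setminus\{p\}$. The centroid of this set is then both $(p+b_j)/2$ and $(p+b_{j+1})/2$. This contradiction proves the claim.

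So every plane through $p$ has constant $c$. If $\Lambda_m$ has colour $c$, all these planes are $c$-linear.

Otherwise, the planes containing $\Lambda_m$ are $c$-twisted, and the other planes through $p$ are $c$-linear. The twisted planes have the same centre $o=(p+b_m)/2$. They also have the same $\varepsilon$, since it is determined by $W_p|_{\Lambda_m}$ and $c$. They cover $X$, so $X$ is symmetric about $o$.

Every line lies in a plane through $p$. By (S1), $\widehat V$ is therefore $c$-linear in the first case and $c$-twisted in the second.

### 4.3. Existence of the models

The first two rows are standard. For $n=3$, the third and fourth rows are the types (Q2) and (P3) of [JKMS].

**Fourth row.** This is the well-known twistor structure. Reverse the complex structure of $\mathbb{CP}^{2m-1}$ along the fibres of $\mathbb{CP}^{2m-1}\to\mathbb{HP}^{m-1}$, and keep it on their orthogonal complement. The result is $Sp(m)$-invariant, and the weight $-2a$ becomes $2a$.

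**Fifth row.** Write $\mathbb{CP}^{2m}=\mathbb P(\mathbb C\oplus\mathbb H^m)$. Away from $[1:0]$, reverse the complex structure in the same way along the fibres of the projection to $\mathbb{HP}^{m-1}$.

In the affine chart $\mathbb H^m$, the vertical space at $v\ne0$ is $\mathbb Hv$. Modify the structure on it to be left multiplication by $i\cos\theta+j\sin\theta$. Here $\theta(|v|)$ is smooth, equals $0$ near $v=0$, and equals $\pi$ for large $|v|$. This defines an $Sp(m)$-invariant almost complex structure on all of $\mathbb{CP}^{2m}$. The weights $-a,-2a$ become $a,2a$.

**Third row.** View $Q_{2m-1}$ as the manifold of oriented planes $P\subset\mathbb Re\oplus\mathbb C^m$, with tangent spaces $P^*\otimes_{\mathbb C}(P^\perp\otimes\mathbb C)$. Let $\mathrm{pr}$ and $\mathrm{pr}^\perp$ be the projections to $P$ and $P^\perp$. Let $j_P$ be the quarter turn of $P$, and let $I$ be the complex structure of $\mathbb C^m$, extended by $Ie=0$. Then
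$$s(P)=\mathrm{pr}^\perp e+\sqrt{-1}\;\mathrm{pr}^\perp I j_P\,\mathrm{pr}\,e$$
is a $U(m)$-invariant section of $P^\perp\otimes\mathbb C$.

This section is nowhere zero: if $e\in P$, then $Ij_Pe$ is a nonzero vector orthogonal to $P$. Reverse the complex structure on the line subbundle $P^*\otimes s$. At the fixed points $s=e$, so the weight $-a$ becomes $a$.

This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

If $U$ is spanned by weights at $p$, call $\dim U$ the *rank* of the face $M(p,U)$. Call a face *linear* if its fixed points have distinct labels $a_q\in V$ such that its weights at $q$ are the vectors $a_s-a_q$ with $s\ne q$.

The equivariant first Chern class of a linear face determines these labels up to translation. Lemma 3.1(c), applied to this class, shows that faces of a linear face are linear, with the same labels.

**Lemma 5.1.** *Let $N=M(p,U)$ have complex codimension one in a face $N'$. Then $N'$ has a fixed point outside $N$. If it has only one, then $N'$ is linear.*

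*Proof.* Let $u_q\notin U$ be the normal weight at $q\in N^T$. All $u_q$ are congruent modulo $U$. The face $S_q=M(q,\mathbb Qu_q)\subset N'$ is a two-sphere. Its other fixed point has the weight $-u_q$, so that point is not in $N$.

Suppose that $z$ is the only fixed point of $N'$ outside $N$. Then $M(z,U)$ has one fixed point, so it is a point. Hence every weight $w$ of $N'$ at $z$ lies outside $U$. The face $M(z,\mathbb Qw)$ has a second fixed point $q\in N$, so it equals $S_q$. Thus the weights of $N'$ at $z$ are exactly the vectors $a_q:=-u_q$, and they are pairwise non-proportional. Put $a_z=0$.

The weights of $N$ at $q$ lie in $U$. Modulo $\mathbb Qa_q$, they agree with the vectors $a_s$ for $s\in N^T\setminus\{q\}$. The only element of $U$ congruent to $a_s$ is $a_s-a_q$. So $N'$ is linear. ∎

Write $g_N(t)=\chi_{-t}(N)$. We use two known facts.

- **Kosniowski's formula** (see [J1, §3]). For a circle action on an almost complex manifold $N$,
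$$g_N=\sum_Ct^{d_-(C)}g_C=\sum_Ct^{d_+(C)}g_C .$$
Here $C$ runs over the fixed components, and $d_\pm(C)$ count the positive and negative normal weights.
- If $\dim N>0$ and the fixed set is finite and nonempty, then $g_N$ has two consecutive nonzero coefficients ([J2, Lemma 2.7]; see also [JT]).

Applying the first fact to a generic circle shows that $g_N$ counts the $T$-fixed points by their number of negative weights. In particular, the Todd genus $g_N(0)$ is nonzero exactly when some fixed point has its weights in an open half-space.

**Lemma 5.2.** *Suppose that the weights at $p$ lie in an open half-space. Let $N\subset N'$ be faces through $p$ of ranks $j\ge1$ and $j+1$. If $N'$ has at most one fixed point outside $N$, then $N$ has complex codimension one in $N'$.*

*Proof.* Choose a circle in $T$ for which $N$ is a fixed component of $N'$. Let $d_\pm=d_\pm(N)$, and let $d=d_-+d_+\ge1$ be the codimension. Components without $T$-fixed points contribute zero to Kosniowski's formula. Also $g_{N'}(0)>0$.

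If there is no further fixed point, then $g_{N'}=t^{d_-}g_N=t^{d_+}g_N$. This forces $d=0$, which is false. So there is one further fixed point, and it is isolated for the circle. Hence
$$g_{N'}=t^{d_-}g_N+t^{k_-}=t^{d_+}g_N+t^{k_+},\qquad k_-+k_+=\dim_{\mathbb C}N'.$$
If $d_-$ and $d_+$ were both positive, then $k_-=k_+=0$, which is impossible. So one of them is zero, and $(1-t^d)g_N=\pm(t^{k_+}-t^{k_-})$. All exponents occurring in $g_N$ are then congruent modulo $d$. By the second fact, $d=1$. ∎

*Proof of Theorem B.* Both hypotheses imply $r\ge2$. In case (1), let $p$ be any fixed point. In case (2), choose $p$ with its weights in an open half-space.

We claim that every face of rank two through $p$ is linear. Suppose that $N_2$ is not. Extend it to a chain
$$N_1\subset N_2\subset\dots\subset N_r=M$$
of faces through $p$, where $N_j$ has rank $j$. None of $N_2,\dots,N_r$ is linear, and $N_1$ has at least two fixed points. By Lemma 5.1, each inclusion of codimension one adds at least two fixed points.

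In case (1), the $r-1$ codimensions sum to at most $n-1$, so at least $2r-n-1$ of them equal one. Therefore $\chi(M)\ge4r-2n>n+1$, a contradiction.

In case (2), Lemmas 5.1 and 5.2 show that every inclusion adds at least two fixed points. Therefore $\chi(M)\ge2r>n+1$, again a contradiction. This proves the claim.

Normalize the labels by $a_p=0$ in all faces of rank at most two through $p$. The $n$ weights at $p$ are distinct, and each weight $w$ labels a fixed point $q_w\ne p$ of $M(p,\mathbb Qw)$.

Any two weights $w\ne w'$ lie in a common face of rank two. Hence $q_w\ne q_{w'}$, and both $w'-w$ and $-w$ are weights at $q_w$. We have found $n+1$ fixed points and all $n$ weights at each of them. They are those of a linear action. ∎

## 6. Proof of Theorem C

### 6.1. Smith theory

The facts in this subsection are classical; compare [Br, Ch. VII] and [P1]. We derive them in the form needed.

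Let $\Sigma\to M$ be the circle bundle with Chern class $x$. By the Gysin sequence, $\Sigma$ is an integral homology sphere. Since $H^1(M;\mathbb Z)=0$, the action of $T=T^5$ lifts to $\Sigma$ [Su], so $\widehat T=T\times S^1$ acts on $\Sigma$. Let $\widehat V$ be the rational character space of $\widehat T$, and let $h$ be restriction to the factor $S^1$.

Call a closed subgroup $K$ *admissible* if $K/K^0$ is an $\ell$-group for some prime $\ell$. By Smith theory [Br, Ch. III], $\Sigma^K$ is then empty or an $\mathbb F_\ell$-homology sphere. It carries a free circle action. So if it is nonempty, it is a connected rational homology sphere of odd dimension. The submanifold $N_K=\Sigma^K/S^1\subset M$ is then a rational cohomology complex projective space with generator $x$.

Over a $T$-fixed point, $\widehat T$ acts on the fibre of $\Sigma$ by a character $p$ with $h(p)=1$. Let $X$ be the set of these characters. The projection $\ker p\to T$ is an isomorphism, and the components of $M^T$ are the manifolds $Y_p=N_{\ker p}$ for $p\in X$.

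Put $m_p=\chi(Y_p)$, so that $\sum_pm_p=n+1$. For nonempty $N_K$, the equality $\chi(N_K)=\chi(N_K^T)$ gives
$$\dim N_K+2=2\sum_{q\in X,\ q|_K=1}m_q .\tag{4}$$

For $q\in X$, consider the equivariant line bundle $\mathcal L_q=(\Sigma\times\mathbb C_q)/S^1$. Its ordinary Chern class is $\pm x$, and its weight over $Y_p$ is $q-p$. Put
$$\eta=TM\otimes\mathbb C+\mathbb C^2-\sum_{q\in X}m_q(\mathcal L_q+\overline{\mathcal L}_q)\in K_T(M).$$
Let $E_p$ be the weight measure of $\eta$ at a point of $Y_p$. Then $E_p(-v)=E_p(v)$, and $E_p$ can be negative only at the vectors $\pm(q-p)$ with $q\in X$.

Apply (4) to subgroups of $\ker p\cong T$. It shows that $E_p$ has total mass zero on the set of characters that are trivial on any given admissible subgroup of $T$. In particular $E_p(0)=0$. Also, $E_p$ has mass zero on $\mathbb Z\ell^eu$ for every primitive character $u$, prime $\ell$ and $e\ge0$. Taking differences gives
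$$\sum_{k\in\mathbb Q_{>0},\ \mathrm{ord}_\ell k=e}E_p(kv)=0\qquad(0\ne v\in V,\ \ell\text{ prime},\ e\in\mathbb Z).\tag{5}$$

**Lemma 6.1.** *If $E_p(kv)\ge0$ for all positive rational $k\notin\{1,2\}$, then $E_p$ vanishes on $\mathbb Qv$.*

*Proof.* Equation (5) for odd $\ell$ and $e\ne0$ shows that $E_p(kv)=0$ unless $|k|$ is a power of $2$. Equation (5) for $\ell=2$ handles the remaining $k$. ∎

It follows that $E_p$, and every weight of $TM$ along $Y_p$, is supported on the subspaces $\mathbb Q(q-p)$. This proves (S1). Since the action is effective, it also shows that $X$ spans $\widehat V$.

For $p\ne q$, put $N_{pq}=N_K$ with $K=(\ker p\cap\ker q)^0$. This manifold is connected, contains $Y_p$ and $Y_q$, and is fixed by $T_{\mathbb Q(q-p)}$. This proves (S2). So $(E_p)$ is a system.

### 6.2. The measure $E_p$ does not depend on $p$

Let $B$ be a plane, and let $F$ split over $B$. For $p\in Z_1$ and $q\in Z_2$, the line $\langle p,q\rangle$ has only two points of $X$. By Lemma 6.1, $E_p$ and $E_q$ vanish on $\mathbb Q(q-p)$. Lemma 2.2(b) therefore gives a measure $\varepsilon$ on $B$ with $E_p|_F=\pi_{p*}\varepsilon$ for all $p\in X_F$.

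We show that $\varepsilon$ is supported in $V$. Fix $o\in B$ with $h(o)=1$. For $p\in Z_1$ we have $E_p(k(o-p))=\varepsilon(ko)$.

Suppose that $\varepsilon(ko)<0$, where $k>0$ and $k\ne1$. Then for every $p\in Z_1$, one of the two points
$$o+(1\pm k)(p-o)$$
lies in $X$, and hence in $Z_1$. Since $Z_1$ is finite, iterating shows that some nonempty product of factors $1\pm k$ equals $1$.

If a prime divides the denominator of $k$, both factors have negative valuation at that prime. If $k\ge3$, both have absolute value greater than $1$. So $k=2$. Lemma 6.1 now shows that $\varepsilon$ vanishes on $\mathbb Qo$.

Thus $\varepsilon$ is supported in $V$, where each $\pi_p$ is the identity. So $E_p|_B$ is independent of $p\in X_B$.

Now let $p,q\in X$ and suppose that $E_p(v)\ne0$. By (S1), some plane contains $p$, $q$ and $v$, so $E_q(v)=E_p(v)$. Hence all $E_p$ equal a single virtual representation $E$ of dimension zero.

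### 6.3. Characteristic classes

Regard $E$ as a product bundle and put $\zeta=\eta-E$. Write $\zeta|_{Y_p}=\sum_v\zeta_{p,v}\otimes\mathbb C_v$, with $\zeta_{p,v}\in K(Y_p)$. We show by induction on $j$ that
$$\mathrm{ch}_j(\zeta_{p,v})=0\quad\text{for all }p\text{ and }v.$$
The case $j=0$ is §6.2.

Let $j\ge1$ and fix $p$. We may assume that $m_p>j$, since otherwise $H^{2j}(Y_p;\mathbb Q)=0$. Define a measure by
$$D(v)=\mathrm{ch}_j(\zeta_{p,v})\in H^{2j}(Y_p;\mathbb Q)\cong\mathbb Q .$$
It is supported on the subspaces $\mathbb Q(q-p)$, because the weights of all the bundles involved lie there.

Fix $q\ne p$. Decompose $\zeta|_{N_{pq}}$ under $T_{\mathbb Q(q-p)}$ into isotypic parts $\zeta_\gamma$, where $\gamma\in V/\mathbb Q(q-p)$. By the Leray–Hirsch theorem, $H_T^*(N_{pq};\mathbb Q)$ is generated over $\mathrm{Sym}\,V$ by $\tau=c_1^T(\mathcal L_p)$. So we can write
$$\mathrm{ch}_j^T(\zeta_\gamma)=\sum_{i=0}^jf_i\tau^i,\qquad f_i\in\mathrm{Sym}^{j-i}V .$$

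Restrict this equation to $Y_p$. There $\tau=\pm x$, and by induction the left side equals $\sum_{v\in\gamma}D(v)\in H^{2j}(Y_p;\mathbb Q)$. The classes $1,x,\dots,x^j$ are nonzero on $Y_p$, so $f_i=0$ for $i<j$.

Next restrict to a point of $Y_q$. The left side vanishes by the case $j=0$, and $\tau=p-q\ne0$. So $f_j=0$ as well.

We conclude that $D\equiv0\pmod{q-p}$ for every $q\ne p$. Suppose that $v$ lies in the support of $D$. Choose a plane $B$ containing $p$ and $v$, and a flat $F$ splitting over $B$. Lemma 2.2(a) gives $D|_F=0$, a contradiction. So $D=0$, which completes the induction.

Thus $\mathrm{ch}^T\zeta$ vanishes on $M^T$. The module $H_T^*(M;\mathbb Q)$ is free over $\mathrm{Sym}\,V$, so restriction to $M^T$ is injective by the localization theorem. Hence $\mathrm{ch}^T\zeta=0$. Forgetting the action gives
$$\mathrm{ch}(TM\otimes\mathbb C)=(n+1)(e^x+e^{-x})-2 .$$
Since $H^*(M;\mathbb Z)$ is torsion free, $p(M)=(1+x^2)^{n+1}$. ∎

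**Remark.** Dessai and Wilking prove that the weights are linear when $r>(n+1)/4$, and this range is optimal for linearity [DW]. The proof above goes below that range because it only shows that the deviation $E_p$ from linearity is independent of $p$. That is enough to determine the Pontryagin class.
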